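\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\CC}{\mathcal C}
\newcommand{\VV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Components of deformation spaces]{Connected components of deformation spaces of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We enumerate the connected components of the space $AH(M)$ of marked hyperbolic 3-manifolds homotopy equivalent to an arbitrary compact hyperbolizable 3-manifold $M$. The case of incompressible boundary is due to Anderson, Canary and McCullough. We also determine which components of the interior of $AH(M)$ are joined by finite chains of bumpings, and when $AH(M)$ has finitely many components. If the boundary is compressible, a component of $AH(M)$ need not be open, and it can contain components of the interior which no chain of bumpings joins.
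\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a compact, oriented, hyperbolizable 3-manifold with a boundary component of genus at least two, and let $AH(M)$ be the space of conjugacy classes of discrete faithful representations of $G=\pi_1(M)$ into $\PSL$. The points of this space are classified by the Ending Lamination Theorem, and the components of its interior are indexed by marked homeomorphism types. Neither fact identifies the connected components of $AH(M)$, since the marked homeomorphism type can change in an algebraic limit. When $\partial M$ is incompressible, Anderson, Canary and McCullough \cite{ACM} showed that the only possible change is a \emph{primitive shuffle}. In that case each component of $AH(M)$ is open, it contains finitely many components of the interior, and any two of these \emph{bump}, that is, have intersecting closures.

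In this paper we enumerate the components of $AH(M)$ for every $M$. All three features of the incompressible picture fail in general. The new invariant records where the 1-handles of $M$ are attached, up to an equivalence relation obtained by iterating the characteristic submanifold decomposition.

\bigskip

A \emph{factor} of $G$ is a conjugate of a non-cyclic term of its Grushko decomposition. Let $\rho\in AH(M)$ and let $M_\rho$ be a compact core of $\Hy/\rho(G)$. Unless $G$ is free, $M_\rho$ is obtained by attaching 1-handles to a collection of \emph{pieces} with incompressible boundary. In the universal cover, each factor $H$ is the stabilizer of exactly one lifted piece $\wt M_H$. We call the components of $\partial\wt M_H$ its \emph{planes}. Every other lifted piece $\wt M_{H'}$ lies behind one of these planes, and we say that this plane \emph{faces} $H'$.

Suppose that $H$ is non-abelian. An element of $H$ is \emph{pinchable} if it generates a maximal abelian subgroup and is represented by a simple closed curve on $\partial M_H$. A \emph{pinchable power} is a non-trivial power of such an element. We define successively coarser partitions $\CC_0,\CC_1,\ldots$ of the set of planes, whose members are called \emph{$i$-chambers}. The $0$-chambers are the single planes. Two distinct $i$-chambers are \emph{linked} if some pinchable power stabilizes both, and $\CC_{i+1}$ is obtained from $\CC_i$ by merging linked chambers. We will see that these partitions are eventually equal to a fixed partition $\CC_\infty$. Write
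$$\phi^i_\rho(H,H')\in\CC_i$$
for the $i$-chamber containing the plane which faces $H'$. For $i\ge1$, a primitive shuffle of $M_H$ induces a canonical bijection of $i$-chambers (Lemma \ref{shuffle}). This gives meaning to the second condition in our main result.

\begin{theorem}\label{main}
Two points $\rho$ and $\rho'$ lie in the same component of $AH(M)$ if and only if
\begin{enumerate}
\item for every factor $H$, the restrictions $\rho|_H$ and $\rho'|_H$ lie in the same component of $AH(H)$, and
\item $\phi^\infty_\rho(H,H')=\phi^\infty_{\rho'}(H,H')$ for every non-abelian factor $H$ and every factor $H'\ne H$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark:} Both conditions are topological. The first says that corresponding pieces differ by a primitive shuffle or, if $H\cong\Z^2$, that the two cusp tori have the same orientation. The $\infty$-chambers correspond to the complementary regions of the preimage of an explicit submanifold of $M_H$, its \emph{nucleus}. Our proof shows that the components of $AH(M)$ correspond to marked homeomorphism types modulo two operations: shuffling a piece, and dragging a foot of a 1-handle through a piece along an arc which misses the nucleus.
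\smallskip

Bumping sees only the first step of the hierarchy. A \emph{chain of bumpings} is a finite sequence of components of the interior of $AH(M)$ in which consecutive terms have intersecting closures.

\begin{theorem}\label{chains}
Let $\rho$ and $\rho'$ lie in components $B$ and $B'$ of the interior of $AH(M)$. Then $B$ and $B'$ are joined by a chain of bumpings if and only if the conditions of Theorem \ref{main} hold with $\phi^1$ in place of $\phi^\infty$.
\end{theorem}

We do not determine which pairs are joined by a chain of length one.

Call a manifold with incompressible boundary and non-abelian fundamental group \emph{permeable} if all of its planes which do not cover tori lie in one $\infty$-chamber. Recall that it has \emph{double trouble} if some thickened torus in its characteristic submanifold has at least two frontier annuli.

\begin{corollary}\label{finite}
Suppose that $M$ has compressible boundary. The component of $AH(M)$ containing $\rho$ is open if and only if every non-abelian piece of $M_\rho$ is permeable. Moreover, $AH(M)$ has finitely many components if and only if no non-abelian piece of $M$ has double trouble, and every compact hyperbolizable 3-manifold homotopy equivalent to such a piece is permeable.
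\end{corollary}

The following special cases show the range of behavior.

\begin{corollary}\label{examples}\
\begin{enumerate}
\item If $\pi_1(M)$ is a free product of closed hyperbolic surface groups and a free group, then $AH(M)$ is connected.
\item If $\partial M$ is compressible, $\pi_1(M)$ is not free, and every piece of $M$ is acylindrical, then no two components of the interior of $AH(M)$ bump. Their closures are the components of $AH(M)$, and none of these is open.
\item There is a manifold $M$ and a component of $AH(M)$ which contains two components of the interior that are not joined by any chain of bumpings.
\end{enumerate}
\end{corollary}

\noindent{\bf History.}
Anderson and Canary \cite{AC} discovered bumping, using a wrapping construction related to the geometric limits of J\o rgensen (see \cite{JM}) and Kerckhoff--Thurston \cite{KT}. The enumeration in the incompressible case is the combination of \cite{ACM} with the Density Theorem, and Holt \cite{Holt} refined it by finding points at which many components bump. Self-bumping was found by McMullen \cite{McM} and Bromberg--Holt \cite{BH}, and failure of local connectivity by Bromberg \cite{Br} and Magid \cite{Mag}. See \cite{survey} for a survey.

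Less has been known about compressible boundary. Canary and McCullough \cite{CM} showed that the interior of $AH(M)$ then typically has infinitely many components. Brock, Bromberg, Canary and Minsky \cite[Section 3]{BBCM} proved, for every $M$, that the marked homeomorphism type is locally constant at minimally parabolic points and at quasiconformally rigid points. Our work starts from the question of what happens at the remaining points. We use the main theorem of \cite{ACM} for the individual pieces, and the limits in Section \ref{constructions} are variants of those in \cite{AC,ACM,KT}.

\subsection*{Outline of the Argument}
In Section \ref{chambers} we construct the nucleus and show that chambers are unaffected by primitive shuffles. In Section \ref{patterns} we use Nielsen reduction to show that two marked manifolds with the same pieces and the same function $\phi^i$ differ by moving the feet of 1-handles within $i$-chambers.

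The main difficulty is the necessity of condition (2), since $\phi^\infty$ is not locally constant. In Section \ref{linking} we encode the facing planes by a linking class $\lambda_\rho\in H^2(H;\Z H)$. Along a convergent sequence this class satisfies
$$\lambda_{\rho_n}=\lambda_\rho+\sum_{j=1}^m h^j_n\xi_j,$$
where the classes $\xi_j$ are fixed and each $h^j_n$ tends to infinity in $H$ while $\rho_n(h^j_n)$ converges. The proof does not require a compact core to embed in the geometric limit. In Section \ref{ruling} we show that such error terms can never add up to a fixed non-zero combination of $\infty$-chambers. It follows that equality of invariants is a closed equivalence relation. It has countably many classes, and so each class is a union of components.

In Section \ref{constructions} we realize the two operations by Dehn filling. The basic mechanism is as follows. If $b$ is pinchable along a plane $P$, and $P'$ is any other plane on which a foot can be placed, then the components of the interior with a foot on $b^nP'$ accumulate on the closure of the one with that foot on $P$. Section \ref{enumeration} assembles the proofs.

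\section{Background}

In this section we fix notation and state the results that we use. Throughout, $o\in\Hy$ is a basepoint, and a tilde over a subset of a manifold denotes its full preimage in the universal cover.

\subsection{Marked homeomorphism types}
A \emph{marked manifold} for a group $G$ is a compact, oriented, hyperbolizable 3-manifold with an identification of $G$ with its group of deck transformations. Two marked manifolds have the same \emph{type} if there is an equivariant, orientation-preserving homeomorphism between their universal covers. Let $\Theta(\rho)$ be the type of $M_\rho$. The interior of $AH(M)=AH(G)$ consists of the geometrically finite representations whose parabolics all lie in rank two abelian subgroups. It has exactly one component $B(M')$ for each type $M'$, and $\Theta=M'$ on it (see \cite[Chapter 7]{CM}). We use the Density Theorem in the following form.

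\begin{theorem}[{Ohshika \cite[Theorem 1.1]{Oh}; see also \cite{NS}}]\label{density}
Every point of $AH(M)$ lies in the closure of some component of the interior.
\end{theorem}

The space $AH(M)$ is locally compact, second countable and Hausdorff. A convergent sequence $\rho_n\to\rho$ will always be represented by a convergent sequence of homomorphisms. Since $G$ is non-abelian, the groups $\rho_n(G)$ are then uniformly discrete \cite{JM}, so for every $R$
\begin{equation}\label{discrete}
\sup_n\#\{g\in G: d(o,\rho_n(g)o)\le R\}<\infty.
\end{equation}
Maximal abelian subgroups of $G$ are malnormal, and distinct factors intersect trivially.

\subsection{Primitive shuffles}\label{shuffleback}
Let $K$ be a marked manifold with incompressible boundary for a non-abelian group $H$. Its characteristic submanifold $\Sigma(K)$ is a disjoint union of $I$-bundles, solid tori and thickened tori, whose frontier consists of essential annuli. Every essential singular annulus is properly homotopic into $\Sigma(K)$ \cite{JS,Jo}. Lifting the homotopy gives the \emph{enclosing property}: if $g\ne1$ stabilizes two planes of $\wt K$, then it stabilizes a component of $\wt\Sigma(K)$ which meets both.

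A solid torus in $\Sigma(K)$ is \emph{primitive} if it meets $\partial K$ in longitudinal annuli and its core generates a maximal abelian subgroup. A homotopy equivalence $s:K\to K'$ compatible with the markings is a \emph{primitive shuffle} if there are unions $\VV$ and $\VV'$ of primitive solid tori of $\Sigma(K)$ and $\Sigma(K')$ such that $s^{-1}(\VV')=\VV$ and $s$ restricts to an orientation-preserving homeomorphism from $Y=\overline{K-\VV}$ to $Y'=\overline{K'-\VV'}$. This defines an equivalence relation on types.

\begin{theorem}[{\cite{ACM}; see \cite[Section 5]{survey}}]\label{acm}
If $\sigma_n\to\sigma$ in $AH(H)$, then $\Theta(\sigma_n)$ and $\Theta(\sigma)$ differ by a primitive shuffle for all large $n$. The components of $AH(H)$ correspond to the primitive shuffle classes of types. There are infinitely many if and only if $K$ has double trouble.
\end{theorem}

The lift of $s$ is a homeomorphism from $\wt Y$ to $\wt Y'$. It therefore induces a map between the trees dual to the lifted frontier annuli of $\VV$ and $\VV'$ which is bijective on edges, and hence is an isomorphism. So $K'$ is obtained by regluing to each solid torus of $\VV$ the same annuli as before. Its type is determined by the cyclic orders in which they are attached, since an equivariant identification of the lifted annuli which respects the cyclic order extends over the lifted solid torus.

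\subsection{Geometrically finite groups}\label{gf}
We use the following results, in which $\Lambda$ denotes the limit set and all groups are torsion-free.
\begin{enumerate}
\item[(a)] (Thurston; see \cite{Mor}.) Let $M'$ be a marked manifold with non-abelian fundamental group, and let $A\subset\partial M'$ consist of all the boundary tori and some disjoint incompressible annuli. Suppose that $(M',A)$ is \emph{pared}: no non-trivial element stabilizes two components of $\wt A$. Then $M'$ has a geometrically finite structure whose cusps correspond to the components of $A$.
\item[(b)] (Thurston; see \cite{Mor}.) Finitely generated subgroups of a geometrically finite group of infinite covolume are geometrically finite.
\item[(c)] (Covering Theorem \cite{Bon,Can}.) Let $\Gamma$ be a finitely generated, freely indecomposable Kleinian group of infinite covolume, with relative compact core $(K,A)$. A finitely generated subgroup which is not geometrically finite contains a finite index subgroup of a conjugate of $\pi_1(F)$, for some component $F$ of $\partial K-A$.
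\item[(d)] (Susskind--Swarup \cite{SS}.) If $J$ and $J'$ are geometrically finite subgroups of a Kleinian group, then so is $J\cap J'$. Each point of $\Lambda(J)\cap\Lambda(J')$ either lies in $\Lambda(J\cap J')$ or is a parabolic fixed point of both groups.
\item[(e)] (Tukia \cite{Tu}.) An isomorphism of geometrically finite groups under which the parabolic elements correspond induces an equivariant homeomorphism of limit sets.
\item[(f)] (Marden \cite{Mar}.) Let $J$ be non-elementary and geometrically finite. If homomorphisms $J\to\PSL$ send parabolics to parabolics and converge to the inclusion, then eventually they are conjugations by quasiconformal maps which converge uniformly to the identity.
\end{enumerate}

\subsection{Dehn filling and bending}\label{bend}
The next lemma is the standard source of limits with new cusps; compare \cite[Section 7]{survey}. We use upper half-space coordinates $(z,t)$ on $\Hy$.

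\begin{lemma}\label{filling}
Let $\tau\in AH(G)$ be geometrically finite with exactly one rank one cusp, generated by $\tau(b):z\mapsto z+1$. Let $c(z)=z+iy$ with $y$ sufficiently large. Then there are $\tau_n\in B(\Theta(\tau))$ such that $\tau_n\to\tau$ and $\tau_n(b^n)\to c$.
\end{lemma}

\begin{proof}
The regions $\{\pm\im z>y/2\}/\langle\tau(b)\rangle$ embed disjointly in $\Hy/\tau(G)$. Remove them and glue the two totally geodesic walls by $c$. By Maskit combination \cite{Mas}, the result is geometrically finite, with group $\hat\Gamma=\langle\tau(G),c\rangle$ and with no rank one cusps. It is the interior of the manifold obtained by attaching $T^2\times I$ to $M_\tau$ along the annulus of the cusp. Filling the new boundary torus along $c\,\tau(b)^{-n}$ turns $T^2\times I$ into a solid torus in which this annulus is longitudinal. So the inclusion of $M_\tau$ into the filled manifold is homotopic to an orientation-preserving homeomorphism.

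The Hyperbolic Dehn Filling Theorem (\cite{BO,Com}; see the statement in \cite[Section 7]{survey}) provides, for large $n$, geometrically finite structures without rank one cusps on the filled manifolds, whose holonomies $\beta_n:\hat\Gamma\to\PSL$ converge to the inclusion. Take $\tau_n=\beta_n\circ\tau$.
\end{proof}

Let $A$ be a co-oriented disk or incompressible annulus, properly embedded in a marked manifold for $G$. Fix a lift $A_0$ of $A$ and a point $x$ of the universal cover outside $\wt A$. If $c\in\PSL$ commutes with the $\rho$-image of the stabilizer of $A_0$, then \emph{bending} $\rho$ along $A$ by $c$ (see \cite{JoM}) gives the representation
$$g\longmapsto \rho(g_1)c^{\epsilon_1}\rho(g_1)^{-1}\cdots\rho(g_m)c^{\epsilon_m}\rho(g_m)^{-1}\,\rho(g),$$
where a path from $x$ to $gx$ crosses $g_1A_0,\ldots,g_mA_0$ in order, with signs $\epsilon_1,\ldots,\epsilon_m$. In effect, the gluing map along $A_0$ is composed with $c$. The result depends continuously on $(\rho,c)$. If $c=\rho(u)$, it has the form $\rho\circ\psi$ for an endomorphism $\psi$ of $G$ which depends on $u$ but not on $\rho$. One may bend along several disjoint surfaces at once.

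\section{Chambers}\label{chambers}

In this section $K$ is a marked manifold for a non-abelian group $H$. We assume that $\partial K$ is incompressible and is not a union of tori. A plane is \emph{toral} if it covers a torus. No pinchable power lies in a rank two abelian subgroup, so each toral plane is an $i$-chamber by itself for every $i$.

\begin{lemma}\label{pinch}
Every non-toral component $F$ of $\partial K$ contains a simple closed curve representing a pinchable element.
\end{lemma}

\begin{proof}
If $K$ is an $I$-bundle, take a curve lying over a two-sided non-separating simple curve in the base. Otherwise $\Sigma(K)\cap F$ is a proper essential subsurface of $F$, and we choose a simple closed curve which cannot be homotoped into it in $F$. Let $b$ generate the stabilizer of a lift of this curve to a plane $P$. If $a\notin\langle b\rangle$ commuted with $b$, then $b$ would stabilize both $P$ and $aP\ne P$. The curve would then be one end of an essential singular annulus, and could be homotoped into $\Sigma(K)\cap F$.
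\end{proof}

\subsection{The nucleus}
We construct compact submanifolds $W_0\supset W_1\supset\cdots$ of the interior of $K$, whose boundaries are incompressible in $K$. Let $W_0$ be the complement of an open collar of $\partial K$. Given a component $Z$ of $W_i$, remove each component of $\Sigma(Z)$ whose fundamental group contains a pinchable power. Here pinchability always refers to $K$. If nothing is removed, keep $Z$. Otherwise call $Z$ \emph{active}, compress what remains of it until the boundary is incompressible, discard all balls, and shrink the result into the interior of $Z$. Doing this for every $Z$ gives $W_{i+1}$.

\begin{proposition}\label{nucleus}
The $i$-chambers are in bijection with the components of $\wt K-\wt W_i$, each component corresponding to the set of planes that it contains. Moreover, $W_{i+1}=W_i$ for all large $i$.
\end{proposition}

We call the eventual value of $W_i$ the \emph{nucleus} of $K$.

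\begin{proof}
The first claim is clear for $i=0$. Assume it for $i$. Compressing, discarding balls and shrinking all enlarge the complement by sets attached along connected surfaces, so they neither create nor merge components. It remains to see the effect of the removed components of $\Sigma(W_i)$. Each is an $I$-bundle or a solid torus, so each of its lifts meets only finitely many components of $\partial\wt W_i$. Some pinchable power therefore stabilizes all the adjacent components of $\wt K-\wt W_i$, and only linked chambers are merged.

Conversely, suppose that a pinchable power $g$ stabilizes two components of $\wt K-\wt W_i$. Then it fixes the path between them in the tree dual to $\partial\wt W_i$. This path enters and leaves each component of $\wt W_i$ on it through two $g$-invariant boundary planes. By the enclosing property these are joined by a $g$-invariant lift of a component of $\Sigma(W_i)$, and that component is removed. So the two chambers are merged, which completes the induction.

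If there are active components for every $i$, then K\"onig's lemma gives a nested sequence $Z_0\supset Z_1\supset\cdots$ of them. None is a product $F\times I$, since an active product is removed entirely. By Kneser--Haken finiteness there is an $n$ such that each component $F$ of $\partial Z_{n+1}$ cobounds a product region $\Pi$ with a component of some $\partial Z_j$, $j\le n$. Disjoint closed incompressible surfaces in $\Pi$ cut it into products \cite{Wa}. Thus $\Pi$ does not contain $Z_{n+1}$, and so meets it only in $F$. The component of $\overline{Z_n-Z_{n+1}}$ containing $F$ then lies in $\Pi$, and is a product joining $F$ to $\partial Z_n$. Hence $Z_n-Z_{n+1}$ is a collar of $\partial Z_n$. This is impossible, because it contains a frontier annulus of $\Sigma(Z_n)$.
\end{proof}

Let $H_C$ denote the stabilizer of a chamber $C$.

\begin{corollary}\label{basic}
For $0\le i\le\infty$ there are finitely many orbits of $i$-chambers, and their stabilizers are finitely generated. No two $\infty$-chambers are linked. If $i\ge1$, then at most one $i$-chamber is $H$-invariant.
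\end{corollary}

\begin{proof}
Only the last claim needs comment. If two $i$-chambers are invariant, then $H$ fixes an edge of the tree dual to $\partial\wt W_i$, so it is the fundamental group of a closed orientable surface $S$. Then $K=S\times I$, whose two planes are linked.
\end{proof}

\subsection{Duality and shuffles}
Fix a finite aspherical simplicial complex $X$ with fundamental group $H$, and let $E=H^2_c(\wt X;\Z)=H^2(H;\Z H)$. There is an equivariant homotopy equivalence $\wt X\to\wt K$, unique up to equivariant homotopy. Poincar\'e duality gives an equivariant map
$$\partial_0:E\cong H^2_c(\wt K)\cong H_1(\wt K,\partial\wt K)\longrightarrow H_0(\partial\wt K)=\Z[\CC_0].$$
Let $\partial_i:E\to\Z[\CC_i]$ be its composition with the projection. The image of $\partial_i$ consists of the elements whose coefficients sum to zero.

\begin{lemma}\label{shuffle}
If $K'$ is a primitive shuffle of $K$ and $1\le i\le\infty$, then there is a unique bijection between the $i$-chambers of $K$ and of $K'$ which identifies the two maps $\partial_i$. It is $H$-equivariant.
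\end{lemma}

\begin{proof}
Uniqueness holds because the image of $\partial_i$ contains all differences of chambers. For existence, use the notation of Section \ref{shuffleback}. Identify $Y$ with $Y'$, and let $\mathcal T$ be the common dual tree.

A \emph{cluster} is a component of $\partial\wt K\cup\wt\VV$. The clusters are obtained from the components of $\partial\wt Y$ by joining those which meet a common lifted solid torus, so the clusters of $K$ and $K'$ are in equivariant bijection. The map induced by $\partial_0$ on clusters is the composition
$$E\to H^2_c(\wt Y)\cong H_1(\wt Y,\partial\wt Y)\to H_0(\partial\wt Y)\to\Z[\text{clusters}],$$
which is the same for $K$ and $K'$. The cores of $\VV$ are pinchable, so $W_1$ misses $\VV$, and for $i\ge 1$ we may regard $\CC_i$ as a partition of the set of clusters. We must show that $K$ and $K'$ give the same partitions.

The frontier annuli are essential, so a plane contains at most one boundary line of each lifted annulus. The tree dual to these lines in a plane therefore embeds in $\mathcal T$. Let $g$ be a non-trivial power of an element $b$ which is pinchable in $K$.

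If $g$ is hyperbolic on $\mathcal T$, then every connected $g$-invariant subset of $\wt K$ meets each lifted annulus along the axis of $g$. So $g$ links only planes in a common cluster, and by Proposition \ref{nucleus} it links no two $i$-chambers for $i\ge1$.

If $g$ is elliptic, then a simple boundary curve representing $b$ can be isotoped into $Y\cap\partial K$, so $b$ is pinchable in $K'$. Furthermore, each $g$-invariant plane of $\wt K$ contains a $g$-invariant component of $\wt Y\cap\partial\wt K$. This component lies in a $g$-invariant plane of $\wt K'$ in the corresponding cluster. Thus each merger that $g$ causes in $K$, at any stage, it also causes in $K'$. The lemma follows by symmetry and induction on $i$.
\end{proof}

\section{Handle patterns}\label{patterns}

In this section we describe marked manifolds for $G$ combinatorially, and find the moves which relate those with the same invariants. If $G$ is free there is only one type \cite{CM}, and if $G$ is freely indecomposable our theorems reduce to \cite{ACM}. Until Section \ref{enumeration} we exclude these two cases.

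A \emph{handle pattern} consists of the following data:
\begin{itemize}
\item a marked manifold $M_H$ for each factor $H$, chosen compatibly with conjugation, so that $G$ acts on the disjoint union of the $\wt M_H$;
\item a $G$-invariant tree $T$ with finitely many orbits of edges, whose vertices are the factors;
\item an equivariant choice, for each oriented edge $e$ with initial vertex $H$, of a plane $p(e)$ of $\wt M_H$, called the \emph{foot} of $e$.
\end{itemize}
If $H$ is non-abelian, we require the feet to be non-toral. If $H\cong\Z^2$, then $M_H=T^2\times I$. One boundary torus is then designated as the cusp, as part of the marking, and all feet lie on the other side. There are two types of such pieces, corresponding to the two components of $AH(\Z^2)\cong\C-\mathbb R$. Note that the edges of $T$ have trivial stabilizers.

Attaching 1-handles equivariantly according to a pattern yields a marked manifold for $G$. It is hyperbolizable by Klein combination, and its type depends only on the pattern, since an attaching disk can be dragged to any position in its plane. Every type arises in this way, by cutting along disks until the boundary is incompressible and absorbing any balls into neighboring pieces. The restrictions on the feet hold because every rank two abelian subgroup is carried by a boundary torus. The plane of $\wt M_H$ facing $H'$ is $p(e)$, where $e$ is the first edge of the path from $H$ to $H'$. Thus a pattern determines functions $\phi^i$.

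We use two moves, each performed equivariantly.
\begin{itemize}
\item An \emph{$i$-move} replaces one foot $p(e)$ by a plane in the same $i$-chamber.
\item Suppose that $e=(H,H')$ and $f=(H,H'')$ lie in different orbits of unoriented edges and $p(e)=p(f)$. \emph{Sliding $e$ over $f$} replaces $e$ by the edge $(H'',H')$, with foot $p(\bar f)$ at $H''$ and $p(\bar e)$ at $H'$.
\end{itemize}
Both moves preserve $\phi^i$. The second is a handle slide, so it also preserves the type.

\begin{proposition}\label{nielsen}
Two handle patterns with the same pieces and the same function $\phi^i$ are related by finitely many $i$-moves and slides.
\end{proposition}

\begin{proof}
We adapt Nielsen's cancellation argument (see \cite[Section I.2]{LS}). Let the patterns be $(T,p)$ and $(T',p')$. For an oriented edge $e$ of $T$, let $\gamma_e$ be the geodesic in $T'$ with the same endpoints, and let $|e|$ be its length. An element of $G$ which fixes a point of $T'$ lies in a factor, and so moves each vertex of $T$ an even distance. Hence
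\begin{equation}\label{mid}
\text{no element fixing a point of $T'$ takes one end of $e$ to the other.}
\end{equation}

Suppose that distinct edges $e$ and $f$ of $T$ have the same initial vertex, and that the maximal common initial segment of $\gamma_e$ and $\gamma_f$ has length $k\ge|f|/2$. If $e=gf$, then $g$ fixes an edge of $T'$, which is impossible. If $e=g\bar f$, then $g$ fixes the midpoint of $\gamma_f$, contrary to \eqref{mid}. So $e$ and $f$ lie in different orbits of unoriented edges. Since $\gamma_e$ and $\gamma_f$ have the same first edge, and the two patterns have the same $\phi^i$, we can arrange that $p(e)=p(f)$ by an $i$-move. We may then slide $e$ over $f$, which replaces $|e|$ by $|e|+|f|-2k$.

Among the patterns obtainable from $(T,p)$, choose one which minimizes the sum of $|e|$ over the orbits of edges, and call it $(T,p)$ again. Then the case $k>|f|/2$ does not occur.

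For each $l$, well-order the orbits of paths of length $l$ in $T'$ so that two orbits are compared first by their initial segments of length $l-1$. Let $\eta(e)$ be the orbit of the initial segment of $\gamma_e$ of length $\lceil|e|/2\rceil$. If $|f|$ is even, then $\eta(f)\ne\eta(\bar f)$ by \eqref{mid}. Suppose that $k=|f|/2$ and $\eta(f)>\eta(\bar f)$. By minimality $k\le|e|/2$, so sliding $e$ over $f$ preserves $|e|$ and $\eta(\bar e)$, and lowers $\eta(e)$. After finitely many such slides no such pair $e,f$ remains.

Now consider a reduced edge path in $T$, and concatenate the corresponding geodesics in $T'$. At most half of each geodesic cancels with either neighbor, and it is never the case that half cancels with both. Therefore $d_{T'}\ge d_T$. Every edge of $T'$ is thus an edge of $T$, and $T=T'$. Finally, $p(e)$ and $p'(e)$ lie in the same $i$-chamber for all $e$, so $i$-moves complete the proof.
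\end{proof}

\section{Linking classes and algebraic limits}\label{linking}

Fix a non-abelian factor $H$ and two factors $H',H''$ different from $H$. Let $X$ and $E$ be as in Section \ref{chambers}. In this section we express the planes facing $H'$ and $H''$ through a class in $E$, and describe how this class changes in a limit.

Let $\rho\in AH(G)$ and let $f:\wt X\to\Hy$ be $\rho|_H$-equivariant, and therefore proper. Suppose that $x$ and $y$ lie outside its image. Choose a path from $y$ to $x$ which misses the image of the 1-skeleton. Its intersection numbers with the images of the 2-simplices form a finitely supported cocycle, whose class we denote by $\lk_f(x,y)\in E$. This is the pullback of the Alexander dual of $[x]-[y]$. It does not depend on the path, and it does not change when $x$, $y$ and $f$ are deformed so that $x$ and $y$ stay outside the image.

\begin{lemma}\label{lambda}
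There is a class $\lambda_\rho=\lambda_\rho(H',H'')\in E$ such that, for any $f$,
$$\lk_f(\rho(g')o,\rho(g'')o)=\lambda_\rho$$
whenever $g'\in H'$ and $g''\in H''$ lie outside a finite set depending on $f$. If $P'$ and $P''$ are the planes facing $H'$ and $H''$ in any handle pattern for $\Theta(\rho)$, then $\partial_0\lambda_\rho=P'-P''$.
\end{lemma}

\begin{proof}
Realize the pattern in $\wt M_\rho\subset\Hy$. The map $f$ is equivariantly homotopic to a map into $\wt M_H$, and the homotopy stays within a bounded distance of $\rho(H)o$. Distinct elements of $H'$ lie in distinct cosets $Hg$, so the distance from $\rho(g')o$ to $\rho(H)o$ tends to infinity as $g'$ leaves finite subsets of $H'$. The distance from $\rho(g')o$ to $\wt M_{H'}$ is constant. So $\rho(g')o$ eventually misses the homotopy and lies behind $P'$. The same applies to $H''$. The intersection with $\wt M_H$ of a path between two such points is a relative 1-cycle with boundary $P'-P''$. This determines the linking class, because $\partial_0$ is injective.
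\end{proof}

In particular $\lambda_\rho$ depends only on $\Theta(\rho)$, and
\begin{equation}\label{difference}
\partial_i\lambda_\rho(H',H'')=\phi^i_\rho(H,H')-\phi^i_\rho(H,H'').
\end{equation}
For $i\ge1$, these differences determine the function $\phi^i_\rho(H,\cdot)$ as $H'$ and $H''$ vary. This is clear if the function is not constant. If it is constant, then its value is $H$-invariant by equivariance, and there is at most one such chamber by Corollary \ref{basic}. It follows that $\phi^i_\rho$ does not depend on the choice of pattern.

We write $h_n\to\infty$ if $h_n$ leaves every finite subset of $H$.

\begin{proposition}\label{jump}
Suppose that $\rho_n\to\rho$ in $AH(G)$. After passing to a subsequence, there are $m\ge0$, classes $\xi_1,\ldots,\xi_m\in E$ and elements $h^j_n\in H$ such that
$$\lambda_{\rho_n}=\lambda_\rho+\sum_{j=1}^mh^j_n\xi_j,$$
where for each $j$ we have $h^j_n\to\infty$ and $\rho_n(h^j_n)$ converges in $\PSL$.
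\end{proposition}

\begin{proof}
Put $\rho_\infty=\rho$. For $n\le\infty$ define a $\rho_n|_H$-equivariant map $f_n:\wt X\to\Hy$ by sending one fixed vertex in each orbit to $o$ and straightening the simplices. Then $f_n\to f_\infty$ uniformly on compact sets.

We first find points $x$ and $y$ which compute all the classes at once. Fix $a\ne1$ in $H'$. Choose $R>0$ so that, for all $n\le\infty$, we have $d(o,\rho_n(a)o)\le R$ and the image of $f_n$ lies within $R$ of $\rho_n(H)o$. Call $g\in H'$ \emph{$n$-bad} if $\rho_n(g)o$ is within $3R$ of $\rho_n(H)o$. Such a $g$ lies in a coset $Hk$ with $d(o,\rho_n(k)o)\le3R$, and each coset meets $H'$ at most once. By \eqref{discrete}, the number of $n$-bad elements is bounded independently of $n$.

Since $\langle a\rangle$ has infinite index in $H'$, we may pass to a subsequence and find $u\in H'$ such that $u\langle a\rangle$ contains no $n$-bad element for any $n\le\infty$. The broken geodesic through the points $\rho_n(ua^k)o$, $k\ge0$, then stays at distance more than $R$ from the image of $f_n$. Let $x=\rho(u)o$, and choose $y$ from $H''$ in the same way. For large $n$ and for $n=\infty$, the points $x$ and $y$ are at distance at least $R/2$ from the image of $f_n$. Moving them out along the broken geodesics and applying Lemma \ref{lambda} gives
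$$\lambda_{\rho_n}=\lk_{f_n}(x,y).$$

Let $D$ be a closed ball with $x$ and $y$ in its interior, and let $S_n$ be the set of simplices of $\wt X$ whose $f_n$-images meet $D$. Each is the translate of one of finitely many fixed simplices by an element $h$ with $\rho_n(h)$ in a fixed compact set. By \eqref{discrete}, the cardinality of $S_n$ is bounded. Pass to a subsequence along which the relative position of any two of these elements $h$, and of each of them and the identity, is either constant or tends to infinity. After a further subsequence,
$$S_n=S^0\sqcup h^1_nS^1\sqcup\cdots\sqcup h^m_nS^m,$$
where the $S^j$ are fixed finite sets, $h^0_n=1$, $(h^j_n)^{-1}h^k_n\to\infty$ for $j\ne k$, and $\rho_n(h^j_n)$ converges to some $\hat h_j$.

Choose a path $\gamma$ from $y$ to $x$ in the interior of $D$ which misses the image of the 1-skeleton under each map $\hat h_jf_\infty$. Let $\omega^j$ be the 2-cochain supported on $S^j$ which records the intersection numbers of $\gamma$ with the images under $\hat h_jf_\infty$. On each simplex of $S^j$, the maps $f_n\circ h^j_n=\rho_n(h^j_n)f_n$ converge uniformly to $\hat h_jf_\infty$ and stay away from $x$ and $y$. So, for large $n$, the intersection cocycle of $\gamma$ and $f_n$ is
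$$\omega^0+h^1_n\omega^1+\cdots+h^m_n\omega^m.$$
The supports of the summands move arbitrarily far apart, so each $\omega^j$ is a cocycle. A simplex outside $S^0$ is outside $S_n$ for large $n$, so its $f_\infty$-image misses the interior of $D$. Hence $\omega^0$ represents $\lk_{f_\infty}(x,y)=\lambda_\rho$. Take $\xi_j=[\omega^j]$.
\end{proof}

\section{Ruling out changes of chamber}\label{ruling}

In this section we prove that the conditions of Theorems \ref{main} and \ref{chains} are necessary. Let $K$ and $H$ be as in Section \ref{chambers}. To have a fixed geometry available, identify $H$ with the image of a representation in $B(K)$. Then the parabolic elements of $H$ are the non-trivial elements of its rank two abelian subgroups, and every finitely generated subgroup of $H$ is geometrically finite by \ref{gf}(b).

\subsection{Stable subgroups}
Let $\sigma\in AH(H)$. A finitely generated subgroup $J\le H$ is \emph{$\sigma$-stable} if $\sigma(J)$ is geometrically finite and $\sigma$ sends no loxodromic element of $J$ to a parabolic. Conjugates of $\sigma$-stable subgroups are $\sigma$-stable, and so are all parabolic subgroups of $H$.

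\begin{lemma}\label{stable}
If $\Theta(\sigma)=K$ and $C,C'$ are distinct $i$-chambers of $K$ which are not linked, then $H_C\cap H_{C'}$ is $\sigma$-stable.
\end{lemma}

\begin{proof}
The group $J=H_C\cap H_{C'}$ is finitely generated, by Corollary \ref{basic} and \ref{gf}(d), and contains no pinchable power. Identify $K$ with a relative compact core $(K,A)$ for $\sigma$. The core of each annulus of $A$ is pinchable, so $\sigma$ makes no loxodromic element of $J$ parabolic. The fundamental group of each component of $\partial K-A$ contains a pinchable element: take a boundary curve if there is one, and use Lemma \ref{pinch} otherwise. So $\sigma(J)$ is geometrically finite by \ref{gf}(c).
\end{proof}

A sequence $g_n$ in $\PSL$ has \emph{poles} $(r,a)\in\widehat\C\times\widehat\C$ if $g_n^{-1}o\to r$ and $g_no\to a$. Equivalently, $g_n\to a$ uniformly on compact subsets of $(\Hy\cup\widehat\C)-\{r\}$, and it is enough to check this on $\widehat\C-\{r\}$. Every unbounded sequence has a subsequence with poles.

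\begin{lemma}\label{product}
Suppose that $\sigma_n\to\sigma$ in $AH(H)$ and that $J_1,\ldots,J_q$ are $\sigma$-stable, with $q\ge1$. Let $k^s_n\in J_s$ be sequences with poles $(r_s,a_s)$, where $r_s\ne a_{s+1}$ for $1\le s<q$. Then $\sigma_n(k^1_n\cdots k^q_n)$ is unbounded.
\end{lemma}

\begin{proof}
If $J$ is infinite and $\sigma$-stable, then \ref{gf}(e) gives an equivariant homeomorphism $\theta_J:\Lambda(J)\to\Lambda(\sigma(J))$. For a loxodromic cyclic group we take the one which matches the attracting fixed points.

We claim that if $k_n\in J$ has poles $(r,a)$, then both $\sigma(k_n)$ and $\sigma_n(k_n)$ have poles $(\theta_Jr,\theta_Ja)$. If $J$ is elementary, this follows from the convergence of the fixed points and of the multipliers or translation vectors of its generators. Otherwise, $\sigma(k_n)\to\theta_Ja$ on the infinite set $\Lambda(\sigma(J))-\{\theta_Jr\}$, and similarly for the inverses, which identifies the poles of $\sigma(k_n)$. Parabolic elements of $H$ are parabolic for every $\sigma_n$, so \ref{gf}(f) gives $\sigma_n(k_n)=w_n\sigma(k_n)w_n^{-1}$ with $w_n$ converging uniformly to the identity. The claim follows.

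Next, if $J$ and $J'$ are $\sigma$-stable and $\theta_J\zeta=\theta_{J'}\zeta'$, then $\zeta=\zeta'$. To see this, apply \ref{gf}(d) to $\sigma(J)$ and $\sigma(J')$. If the common image is a parabolic fixed point of both, then $\zeta$ and $\zeta'$ are fixed by commuting parabolics, and are equal. Otherwise it is the limit of $\sigma(k_n)o$ for a sequence $k_n\in J\cap J'$, which we may assume has poles $(r,a)$. By the claim, $\theta_Ja=\theta_J\zeta$ and $\theta_{J'}a=\theta_{J'}\zeta'$, so $\zeta=a=\zeta'$.

Thus the sequences $\sigma_n(k^s_n)$ have poles $(r'_s,a'_s)$ with $r'_s\ne a'_{s+1}$. Applying them to $o$ one at a time, from the right, gives $\sigma_n(k^1_n\cdots k^q_n)o\to a'_1$.
\end{proof}

\subsection{Sums of error terms}
We come to the central step of the argument. By convention $\infty+1=\infty$.

\begin{proposition}\label{key}
Let $0\le i\le\infty$, and suppose that
$$\xi_0+\sum_{j=1}^mh^j_n\xi_j=0\quad\text{in }\Z[\CC_i]$$
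for all $n$, where the coefficients of each $\xi_j$ sum to zero and $h^j_n\to\infty$. Suppose that for each $j\ge1$ there is a convergent sequence $\sigma_n\to\sigma$ in $AH(H)$, which may depend on $j$, such that $\sigma_n(h^j_n)$ is bounded and $H_C\cap H_{C'}$ is $\sigma$-stable for all distinct, unlinked $C,C'\in\CC_i$. Then the image of $\xi_0$ in $\Z[\CC_{i+1}]$ is zero.
\end{proposition}

\begin{proof}
Fix an $H$-invariant family of disjoint closed horoballs at the parabolic points of $H$. Let $U$ be the convex hull of $\Lambda(H)$ with their interiors removed. Then $U/H$ is compact, and we may assume that $o\in U$. For a toral chamber $C$, let $Q(C)$ be the horoball stabilized by $H_C$. For any other $C\in\CC_i$, let $Q(C)$ be the convex hull of $\Lambda(H_C)$. If $C$ and $C'$ are linked, then $Q(C)$ and $Q(C')$ share the axis of a pinchable power.

Since $H_C$ is geometrically finite, it acts cocompactly on the intersection of $U$ with any closed bounded neighborhood of $Q(C)$. There are finitely many orbits of chambers, so
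\begin{equation}\label{locfin}
\text{for each $R$, only finitely many $C\in\CC_i$ have $d(o,Q(C))\le R$.}
\end{equation}
Assume that the conclusion fails. We pass to subsequences freely, and all bounds below are independent of $n$.

\medskip\noindent\emph{Step 1: a path of chambers.}
By splitting terms, we may assume that $\xi_j=A_j-A'_j$ is a difference of two chambers for $j\ge1$. Consider the graph with vertex set $\CC_i$ and edges $h^j_n\{A_j,A'_j\}$. On each of its components the coefficients of $\xi_0$ sum to zero. So some component contains chambers $C$ and $C'$ from the support of $\xi_0$ which lie in different $(i+1)$-chambers. Join them by an embedded path
$$C=C^0_n,\ C^1_n,\ \ldots,\ C^l_n=C',\qquad l\le m.$$
We may assume that $C$, $C'$, $l$ and the index $j$ of each edge do not depend on $n$. If the $s$th edge has index $j$, put $x^s_n=h^j_no$. This point is a bounded distance from both $Q(C^{s-1}_n)$ and $Q(C^s_n)$. Also $o$ is a bounded distance from $Q(C)$ and $Q(C')$.

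Let $I$ be the set of $s$ such that $C^s_n$ can be reached from $C^0_n$ by a sequence of links between chambers of the path. We may assume that $I$ does not depend on $n$. It contains $0$ but not $l$. Let $\nu=\max I$, and let $h_n=h^j_n$ be the element with $x^{\nu+1}_n=h_no$. Let $\sigma_n\to\sigma$ be the sequence associated to this $j$. We will show that $\sigma_n(h_n)$ is unbounded, which is a contradiction.

\medskip\noindent\emph{Step 2: subdividing a geodesic.}
There are two broken geodesics from $o$ to $h_no$, each with at most $m+1$ segments. The first follows a sequence of links from $C^0_n$ to $C^\nu_n$, with breaks on the common axes. Each of its segments is a bounded distance from a single $Q(C^s_n)$ with $s\in I$. The second passes through $x^l_n,x^{l-1}_n,\ldots,x^{\nu+1}_n$. Each of its segments is a bounded distance from a single $Q(C^s_n)$ with $s>\nu$, and so with $s\notin I$.

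Polygons in $\Hy$ are thin, and closed neighborhoods of convex sets are convex. We can therefore divide $[o,h_no]$ into a bounded number of intervals, each lying a bounded distance from both $Q(A)$ and $Q(A')$ for some pair of distinct, unlinked chambers $A,A'$. If a division point lies inside one of the horoballs, add the two points at which the geodesic enters and leaves that horoball, and delete the division points between them. Now all division points lie in $U$, and each interval is either of the kind just described or lies in a horoball.

Approximate the division points by points of the orbit $Ho$. This gives a factorization $h_n=t^1_n\cdots t^q_n$, with $q$ fixed, in which $t^1_n\cdots t^s_no$ is a bounded distance from the $s$th division point. Fix $s$, and translate the $s$th interval by $(t^1_n\cdots t^{s-1}_n)^{-1}$. For an interval of the first kind we obtain distinct, unlinked chambers $A,A'$ whose sets $Q$ are a bounded distance from both $o$ and $t^s_no$. By \eqref{locfin} we may assume that $(A,A')$ and $(t^s_n)^{-1}(A,A')$ do not depend on $n$. Then $t^s_n$ lies in a fixed right coset of $H_A\cap H_{A'}$. For an interval in a horoball, the same argument places $t^s_n$ in a fixed right coset of a parabolic subgroup. In both cases the subgroup is $\sigma$-stable.

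\medskip\noindent\emph{Step 3: the product is unbounded.}
We may assume that each sequence $t^s_n$ is constant or has poles. They are not all constant, since $h_n\to\infty$. Absorb the constant terms into their neighbors and renumber. Then each $t^s_n$ has poles and lies in $u_sJ_sv_s$, where $u_s,v_s\in H$ are fixed and $J_s$ is $\sigma$-stable. The division points occur in order along a geodesic, so $o$ is a bounded distance from the segment joining $(t^s_n)^{-1}o$ to $t^{s+1}_no$. These two sequences of points therefore have different limits.

Put $w_0=1$, $w_s=w_{s-1}u_sv_s$ and $k^s_n=w_{s-1}t^s_nw_s^{-1}$. Then $k^s_n$ lies in a fixed conjugate of $J_s$, the poles of these sequences satisfy $r_s\ne a_{s+1}$, and $h_n=k^1_n\cdots k^q_nw_q$. By Lemma \ref{product}, $\sigma_n(h_n)$ is unbounded.
\end{proof}

\subsection{Invariance}
Condition (1) of Theorem \ref{main} is necessary because restriction to a factor is continuous. We now treat condition (2).

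\begin{proposition}\label{closure}
The function $\rho\mapsto\phi^1_\rho$ is constant on the closure of each component of the interior of $AH(G)$.
\end{proposition}

\begin{proof}
Suppose that $\rho_n\to\rho$ and that $\Theta(\rho_n)$ is constant. Fix $H,H',H''$ as in Section \ref{linking}. Then $\lambda_{\rho_n}$ is a constant class $\lambda$, and Proposition \ref{jump} gives
$$(\lambda_\rho-\lambda)+\sum_j h^j_n\xi_j=0.$$
Let $K=\Theta(\rho|_H)$ and apply its map $\partial_0$. By Lemma \ref{stable}, Proposition \ref{key} applies with $i=0$ and $\sigma_n=\rho_n|_H$. Hence $\partial_1\lambda_\rho=\partial_1\lambda$. By Theorem \ref{acm} and Lemma \ref{shuffle}, the map $\partial_1$ is the same for $\Theta(\rho_n|_H)$ as for $K$. The result follows from \eqref{difference} and the remarks after it.
\end{proof}

For components of $AH(G)$ we need a standard fact from general topology.

\begin{lemma}\label{countable}
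Let $\mathcal U$ be locally compact, second countable and Hausdorff, and let $\ell$ be a map from $\mathcal U$ to a countable set. If $\{(x,y):\ell(x)=\ell(y)\}$ is closed in $\mathcal U\times\mathcal U$, then $\ell$ is constant on each component of $\mathcal U$.
\end{lemma}

\begin{proof}
Suppose that $\ell(x)\ne\ell(y)$. Exhaust $\mathcal U$ by compact sets $\mathcal U_k$ containing $x$ and $y$, each in the interior of the next. The quotient of $\mathcal U_k$ by the closed relation is compact and Hausdorff, and it embeds in the quotient of $\mathcal U_{k+1}$. Repeated use of the Tietze extension theorem gives a continuous function $\mathcal U\to[0,1]$ which is constant on the fibers of $\ell$ and takes $x$ to $0$ and $y$ to $1$. Its image is countable, so $x$ and $y$ lie in different components.
\end{proof}

\begin{proposition}\label{necessary}
The function $\rho\mapsto\phi^\infty_\rho$ is constant on each component of $AH(G)$.
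\end{proposition}

\begin{proof}
Fix $H,H',H''$ and a marked manifold $K$ for $H$. Let $\mathcal U$ be the set of $\rho$ for which $\Theta(\rho|_H)$ is a primitive shuffle of $K$. It is open and closed by Theorem \ref{acm}. By Lemma \ref{shuffle}, all of these types have the same $H$-set $\CC_\infty$ and the same map $\partial_\infty$. In none of them are two $\infty$-chambers linked. So by Lemma \ref{stable}, $H_C\cap H_{C'}$ is $\rho|_H$-stable for every $\rho\in\mathcal U$ and all distinct $C,C'\in\CC_\infty$.

Set $\ell(\rho)=\partial_\infty\lambda_\rho$. Suppose that $\rho_n\to\rho$ and $\rho'_n\to\rho'$ in $\mathcal U$, and that $\ell(\rho_n)=\ell(\rho'_n)$ for all $n$. Apply Proposition \ref{jump} to both sequences and subtract. This gives
$$\ell(\rho)-\ell(\rho')+\sum_jh^j_n\xi_j=0\quad\text{in }\Z[\CC_\infty],$$
where each $\xi_j$ lies in the image of $\partial_\infty$, each $h^j_n\to\infty$, and for each $j$ either $\rho_n(h^j_n)$ or $\rho'_n(h^j_n)$ converges. Proposition \ref{key} shows that $\ell(\rho)=\ell(\rho')$. By Lemma \ref{countable}, $\ell$ is constant on components, and the result follows from \eqref{difference}.
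\end{proof}

\section{Constructing limits}\label{constructions}

In this section we realize $i$-moves and primitive shuffles inside $AH(G)$. Both constructions combine bending with Lemma \ref{filling}.

\subsection{Moving a foot}
Fix a handle pattern and an oriented edge $e$ whose initial vertex $H$ is non-abelian. For a non-toral plane $P$ of $\wt M_H$, let $M[P]$ be the type obtained by changing the foot of $e$ to $P$, and let $B[P]=B(M[P])$. We say that a pinchable element $b$ is \emph{pinchable along $P$} if it generates the stabilizer of a lift to $P$ of a simple closed curve $\beta\subset\partial M_H$.

\begin{proposition}\label{foot}
Suppose that $b$ is pinchable along $P$, and let $P'$ be any non-toral plane of $\wt M_H$. Then there are $\rho_n\in B[b^nP']$ which converge, as $n\to+\infty$, to a point of the closure of $B[P]$.
\end{proposition}

\begin{proof}
Use \ref{gf}(a) to give the pieces geometrically finite structures, with a rank one cusp along $\beta$ and no other rank one cusps. A thickened torus is given the structure of a rank two parabolic group. In the conformal boundaries choose small, disjoint, closed round disks in the positions prescribed by the pattern of $M[P']$. Remove the half-spaces that they bound, and glue the resulting planes in pairs. This Klein combination \cite{Mas} gives a geometrically finite representation $\tau$ of type $M[P']$ with one rank one cusp. Normalize so that $\tau(b)(z)=z+1$. Let $\Delta\subset\C$ be the disk used for the foot of $e$, and let $A\subset M[P']$ be the cocore of the corresponding handle, co-oriented along $e$.

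For large $L$, the half-plane $\{\im z>L\}$ lies in the domain of discontinuity of $\tau(H)$ and corresponds to a part of $P$. Its quotient by $\tau(b)$ embeds in the conformal boundary of the piece and misses all the chosen disks. Choose $c$ as in Lemma \ref{filling}, with $y$ so large that $c\Delta$ lies in this half-plane. Since $\Delta$ is disjoint from its translates under $\langle\tau(b)\rangle$, so is $c\Delta$. We may therefore repeat the Klein combination with $c\Delta$ in place of $\Delta$, composing the gluing map with $c$. The result $\tau'$ has type $M[P]$, and it lies in the closure of $B[P]$ by Lemma \ref{filling}. It is obtained by bending $\tau$ along $A$ by $c$.

Similarly, bending $\tau$ by $\tau(b^n)$ amounts to using the disk $\tau(b^n)\Delta$, and gives a representation of type $M[b^nP']$. This representation is $\tau\circ\psi_n$, where $\psi_n$ is the automorphism of $G$ which multiplies the edge $e$ of the graph of groups by $b^n$. Let $\tau_n\to\tau$ be given by Lemma \ref{filling}, and put $\rho_n=\tau_n\circ\psi_n$. Since $\tau_n$ has the same type as $\tau$, we have $\rho_n\in B[b^nP']$. Finally, $\rho_n$ is obtained by bending $\tau_n$ by $\tau_n(b^n)$, which converges to $c$. So $\rho_n\to\tau'$.
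\end{proof}

\begin{corollary}\label{moves}
Let $P'$ and $P''$ be non-toral planes. If they lie in the same $1$-chamber, then $B[P']$ and $B[P'']$ are joined by a chain of bumpings. If they lie in the same $\infty$-chamber, then $B[P']$ and $B[P'']$ lie in the same component of $AH(G)$.
\end{corollary}

\begin{proof}
Let $b$ be pinchable along $P$ and let $k>0$. If $b^k$ stabilizes $P'$, then $B[b^{kn}P']=B[P']$ for all $n$, so the closures of $B[P']$ and $B[P]$ meet. This proves the first claim.

Now suppose inductively that, for each non-toral $i$-chamber $C$, all the $B[P']$ with $P'\in C$ lie in one component of $AH(G)$. If $b^k$ stabilizes $C$, then this component contains every $B[b^{kn}P']$. It is closed, so it meets the closure of $B[P]$, and hence contains $B[P]$. Thus linked $i$-chambers determine the same component, which completes the induction.
\end{proof}

\subsection{Shuffling a piece}
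The next result carries the construction of \cite{AC} and \cite[Theorem B]{ACM} over to manifolds with 1-handles.

\begin{proposition}\label{realize}
Let $K$ be a non-abelian piece of a marked manifold $M_1$ for $G$, and let $K'$ be a primitive shuffle of $K$. Then $B(M_1)$ is joined by a chain of bumpings to some $B(M_2)$, where $M_2$ has the piece $K'$ in place of $K$, and the same other pieces as $M_1$.
\end{proposition}

\begin{proof}
By Section \ref{shuffleback}, it is enough to change the cyclic order around one primitive solid torus $V$ at a time. Let $b$ generate the stabilizer of a lift of $V$, and let $A_1,\ldots,A_m$ be the frontier annuli, co-oriented away from $V$. Move the 1-handles off $V$ and let $Y=\overline{M_1-V}$. Since $\langle b\rangle$ is maximal abelian, and so malnormal, each component of $Y$ is pared by its boundary tori and the annuli $A_j$ that it contains. Give it a geometrically finite structure with these cusps.

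At the cusp $A_j$, use coordinates in which $b$ acts by $z\mapsto z+1$. For large $L$, the $2m$ regions $\{\pm\im z>L\}/\langle b\rangle$ embed disjointly. Remove them. Let $\mathbf y=(y_1,\ldots,y_m)$ be real numbers, any two differing by more than $2L$. Remove the slabs $\{|\im z-y_j|<L\}$ from $\Hy/\langle z\mapsto z+1\rangle$, and glue the two walls at $A_j$ to the two walls of the $j$th slab by $z\mapsto z+iy_j$. This Maskit combination gives a geometrically finite representation $\tau_{\mathbf y}$ of $G$ with one rank one cusp. Its type is obtained by attaching a solid torus to $Y$ along the annuli $A_j$ in the order of the numbers $y_j$. Changing $\mathbf y$ to $\mathbf y'$ bends $\tau_{\mathbf y}$ along each $A_j$ by $z\mapsto z+i(y'_j-y_j)$.

Choose $\mathbf y$ so that $\tau=\tau_{\mathbf y}$ has type $M_1$. Let $c(z)=z+iy$ and $\tau_n$ be given by Lemma \ref{filling}. Choose integers $k_j$ so that the numbers $y'_j=y_j+k_jy$ differ by more than $2L$ and occur in the desired new order. Bend $\tau_n$ along each $A_j$ by $\tau_n(b^{nk_j})$. This precomposes $\tau_n$ with a product of Dehn twists in the annuli $A_j$, which is a homeomorphism of $M_1$. The resulting representations therefore lie in $B(M_1)$, and they converge to $\tau_{\mathbf y'}$. By Lemma \ref{filling}, the limit also lies in the closure of $B(\Theta(\tau_{\mathbf y'}))$.
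\end{proof}

\section{The enumeration}\label{enumeration}

\begin{proof}[Proof of Theorems \ref{main} and \ref{chains}]
If $G$ is free, then the interior of $AH(M)$ is connected, and so is $AH(M)$ by Theorem \ref{density}. If $G$ is freely indecomposable, then condition (2) is empty and the results are in \cite{ACM}. In the remaining cases, necessity follows from Propositions \ref{closure} and \ref{necessary}.

For sufficiency, let $i$ be $1$ or $\infty$, and suppose first that $\rho$ and $\rho'$ lie in the interior and satisfy the conditions for $\phi^i$. By condition (1), Theorem \ref{acm} and Proposition \ref{realize}, a chain of bumpings joins $B(\Theta(\rho))$ to some $B(M_2)$, where $M_2$ has the same pieces as $\Theta(\rho')$. By Proposition \ref{closure}, the function $\phi^1$ does not change along the chain, and hence neither does $\phi^\infty$. Proposition \ref{nielsen} now relates handle patterns for $M_2$ and $\Theta(\rho')$ by slides and $i$-moves. Slides preserve the type, and Corollary \ref{moves} applies to each $i$-move. This proves Theorem \ref{chains}, and Theorem \ref{main} for interior points.

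By Theorem \ref{density}, an arbitrary point lies in the closure of a component of the interior, and by Proposition \ref{closure} it has the same invariants as that component. Theorem \ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
By Lemma \ref{shuffle}, permeability depends only on the primitive shuffle class. If all non-abelian pieces of $M_\rho$ are permeable, then condition (2) of Theorem \ref{main} follows from condition (1), since feet are non-toral. The component of $\rho$ is then defined by (1), which is an open condition by Theorem \ref{acm}.

Suppose instead that a piece $M_H$ is not permeable. We may replace $\rho$ by an interior point of its component. Choose a handle pattern and an edge $e$ at $H$, with foot $P$. By Lemma \ref{pinch}, some $b$ is pinchable along $P$. Let $P'$ be a non-toral plane in an $\infty$-chamber $C'$ which does not contain $P$. No non-trivial power of $b$ stabilizes $C'$, since no two $\infty$-chambers are linked. So the chambers $b^nC'$ are distinct, and by Theorem \ref{main} the sets $B[b^nP']$ lie in distinct components of $AH(M)$. By Proposition \ref{foot}, they accumulate on the component of $\rho$. That component is therefore not open, and there are infinitely many components.

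Every choice of marked manifolds for the conjugacy classes of factors occurs in some handle pattern. So if any of them is not permeable, then $AH(M)$ has infinitely many components. Otherwise its components correspond to the choices of a component of $AH(H)$ for each conjugacy class of factors $H$, and Theorem \ref{acm} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) A closed hyperbolic surface group has only one type of marked manifold. It is an $I$-bundle, whose two planes are linked. So the conditions of Theorem \ref{main} always hold.

(2) Every marked manifold for a factor is acylindrical \cite{Jo}. It has no non-trivial shuffles and no linked planes, so $\CC_\infty=\CC_0$, and it is not permeable. By Proposition \ref{nielsen}, the invariants in Theorem \ref{main} determine the type. Now apply Theorem \ref{density} and Corollary \ref{finite}.

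(3) Let $a_0$ and $a_1$ be non-separating simple closed curves which fill a closed orientable surface $S$ of genus at least two. Let $A_j$ be an annular neighborhood of $a_j\times\{j\}$ in $S\times\{j\}$, and let $F$ be a one-holed torus. Form $K$ from $S\times[0,1]$ by attaching a copy of $F\times I$ to each $A_j$ along $\partial F\times I$. Then $K$ is hyperbolizable and has two boundary components, the top and the bottom, both incompressible.

Since the curves fill, the pared manifold $(S\times[0,1],A_0\cup A_1)$ is acylindrical. So $\Sigma(K)$ consists of the two copies of $F\times I$. The curves $a_j$ are pinchable, so $W_1$ is a copy of $S\times[0,1]$ and $W_2$ is empty. By Proposition \ref{nucleus}, no $1$-chamber contains both a top plane and a bottom plane, while all planes lie in one $2$-chamber.

Let $M$ be obtained from $K$ by attaching a 1-handle with both feet on the top. Let $M'$ be the marked manifold obtained by moving one foot to the bottom. The two have the same pieces and the same function $\phi^\infty$, but different functions $\phi^1$. By Theorems \ref{main} and \ref{chains}, $B(M)$ and $B(M')$ lie in the same component of $AH(M)$, and no chain of bumpings joins them.
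\end{proof}

\end{document}
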